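\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{parskip}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\renewcommand{\Im}{\operatorname{Im}}
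\renewcommand{\Re}{\operatorname{Re}}

\title[Spectral averaging for singular site laws]{Spectral averaging and a Lipschitz Wegner estimate for singular site laws in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Anderson model on $\Z^d$, $d\ge1$, has a bounded density of states whenever its site law is compactly supported and $s$-Frostman for some $s>0$. This holds at all energies and all positive disorder strengths. The law may be singular, and its Fourier transform need not decay.

The result is local. There is a cube, depending only on $d$ and $s$, such that averaging over the potentials in this cube gives the spectral measure of its center a locally bounded density, uniformly in the potential outside. We deduce a Wegner estimate that is linear in both the volume and the length of the energy interval, and the Simon--Wolff criterion for Frostman laws. We also show that the density of states is $C^\infty$ in the localized regime. For Jacobi operators, our theorem removes the restriction $s>1/2$ from the spectral averaging theorems of Li, Pham, Pham, and Shen.
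\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

We show that lattice hopping converts a singular random potential into absolutely continuous spectral averages. The mechanism works for site laws of any positive dimension, in every lattice dimension, and inside or outside the localized regime. Theorem~\ref{thm:dos} is its principal consequence. After stating it, we give the local theorem behind it and then the other applications.

Consider the Anderson model $H=\Delta+V$ on $\ell^2(\Z^d)$. Here $\Delta$ is the adjacency matrix of the lattice, and $V$ is multiplication by independent real variables $v_x$ with a common law $\mu$. The density of states measure is
\[
\mathcal N(I)=\E\langle\one_I(H)\delta_0,\delta_0\rangle,\qquad I\subset\R\text{ Borel}.
\]
Suppose that $\mu$ is \emph{$s$-Frostman} for some $0<s\le1$, so that $\mu(I)\le C|I|^s$ for all intervals $I$. Such laws are also called H\"older continuous.

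The simplest case is that of no hopping, where $\mathcal N=\mu$. Averaging over one site does not use the hopping, so it can only reproduce the regularity of $\mu$. It gives
\begin{equation}\label{eq:classical}
\mathcal N(I)\lesssim|I|^s
\end{equation}
for intervals $I$; see \cite{CKM87,CHK07,CGK09}. The case $s=1$ is Wegner's estimate \cite{Weg81}. For $s<1$, this bound leaves room for $\mathcal N$ to be singular.

\textit{\textbf{Question 1.} Is the density of states measure absolutely continuous for every Frostman site law, even a singular one?}

\begin{theorem}\label{thm:dos}
Let $d\ge1$ and $0<s\le1$, and let $\mu$ be a compactly supported $s$-Frostman probability measure. Then the density of states measure of the Anderson model on $\Z^d$ with site law $\mu$ is absolutely continuous, and its density is bounded.
\end{theorem}

The theorem applies, for example, to the middle-thirds Cantor law at any nonzero coupling.

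In one dimension the answer to Question~1 is known. Simon and Taylor \cite{ST85} and Campanino and Klein \cite{CK86} discovered that $\mathcal N$ can be much smoother than $\mu$. Klein, Lacroix, and Speis \cite{KLS89} treated singular laws with decaying Fourier transform on strips. Bourgain \cite[Theorem~3]{Bou12} showed that on $\Z$ every compactly supported Frostman law has a $C^\infty$ density of states, using expansion in $\SL_2(\R)$. These arguments rest on transfer matrices of a fixed size. For $d\ge2$ and a general Frostman law, we know of no earlier improvement of the exponent in \eqref{eq:classical} that is valid at all energies.

\subsection{Averaging over a finite cube}

We work with a wider class of operators, which allows magnetic fields and different laws at different sites. Let $\Lambda\subset\Z^d$. A \emph{hopping matrix} on $\Lambda$ is a bounded Hermitian matrix $T$ with $T(x,y)=0$ unless $x$ and $y$ are nearest neighbors. We put $H=T+V$ and write $G(x,y;z)$ for the entries of $(H-z)^{-1}$. The spectral measure of a vector $u$ is denoted by $\sigma_u$, and $\sigma_x=\sigma_{\delta_x}$. Let $B_r=\{x\in\Z^d:|x|_\infty\le r\}$.

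\begin{definition}
Let $0<s\le1$ and $b\ge2$. A probability measure $\mu$ is \emph{$(s,b)$-regular} if it is supported in $[-b,b]$ and $\mu(I)\le b|I|^s$ for every interval $I$. A hopping matrix $T$ is \emph{$b$-regular} on a set $S$ if $b^{-1}\le|T(x,y)|\le b$ for all neighbors $x,y\in S$.
\end{definition}

\begin{theorem}\label{thm:local}
For every $d\ge1$ and $0<s\le1$ there is an integer $L=L(d,s)$ with the following property. Let $B_L\subset\Lambda\subset\Z^d$, and let $T$ be a hopping matrix on $\Lambda$ that is $b$-regular on $B_L$. Suppose that the potentials $v_x$, $x\in B_L$, are independent with $(s,b)$-regular laws, and that all other potentials are fixed real numbers. Then
\begin{equation}\label{eq:local}
|\E\,G(0,0;z)|\le C(d,s,b)\qquad\text{whenever }\Im z>0\text{ and }|z|\le b.
\end{equation}
In particular, $\E\,\sigma_0$ is absolutely continuous, and its density on $(-b,b)$ is at most $C(d,s,b)$.
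\end{theorem}

The starting point of this work is a paper of Li, Pham, Pham, and Shen \cite{LPPS26}, who studied averaging over finitely many singular sites for Jacobi operators. They obtained absolutely continuous averages from $m$ random $s$-Frostman sites when $m(s-\frac12)>\frac12$ for finite matrices, and when $m$ is even and $m(s-\frac12)>1$ on the half-line \cite[Theorems~1.12 and~1.14]{LPPS26}. Their $L^2$ estimates for Fourier integral operators give no decay when $s\le1/2$.

\textit{\textbf{Question 2.} Can finitely many sites produce an absolutely continuous spectral average when $s\le1/2$?}

The case $d=1$ of Theorem~\ref{thm:local} shows that they can.

\begin{corollary}\label{cor:jacobi}
For every $0<s\le1$ there is an integer $m=m(s)$ with the following property. Let $H$ be a bounded Jacobi operator on $\{1,2,\dots\}$, or on $\{1,\dots,n\}$ with $n\ge m$, with fixed nonzero off-diagonal entries. Suppose that its first $m$ diagonal entries are independent with compactly supported $s$-Frostman laws, and that the others are fixed. Then $\E\,\sigma_u$ is absolutely continuous for every $u\in\ell^2$, and has a bounded density if $u$ is finitely supported. In the finite case, the law of each ordered eigenvalue has a bounded density.
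\end{corollary}

By Frostman's lemma, it follows that for $n\ge m(s)$ each ordered eigenvalue maps $A^n$ onto a set of positive Lebesgue measure whenever $A\subset\R$ is Borel and $\dim_HA>s$. For these maps, the dimension threshold therefore tends to $0$ as $n\to\infty$, rather than to $1/2$.

\subsection{Wegner and Minami estimates}

For a finite box $\Lambda\subset\Z^d$, let $H_\Lambda$ be the restriction of $H$ to $\ell^2(\Lambda)$, and let $N_\Lambda(I)=\tr\one_I(H_\Lambda)$.

\begin{theorem}\label{thm:wegner}
Let $T$ be $b$-regular on $\Z^d$, and let all the potentials be independent with $(s,b)$-regular laws. There are constants $n_0=n_0(d,s)$ and $C=C(d,s,b)$ such that, for every box $\Lambda$ with at least $n_0$ sites on each side and every bounded interval $I$,
\begin{align}
\E\,N_\Lambda(I)&\le C|I|\,|\Lambda|,\label{eq:wegner}\\
\E\bigl[N_\Lambda(I)(N_\Lambda(I)-1)\bigr]&\le C|I|^{1+s}|\Lambda|^2.\label{eq:minami}
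\end{align}
\end{theorem}

The estimates of Combes, Germinet, and Klein \cite{CGK09} have $|I|^s$ and $|I|^{2s}$ in place of $|I|$ and $|I|^{1+s}$. For $d=1$, Bourgain \cite{Bou14} obtained bounds with the exponents $1$ and $1+s$ in boxes of size $|\Lambda|\gtrsim\log(1/|I|)$. In Theorem~\ref{thm:wegner}, the minimal size of the box does not depend on $I$.

\subsection{The localized regime}

Where the Green's function decays, boundedness of the density improves to smoothness.

\begin{theorem}\label{thm:smooth}
In the setting of Theorem~\ref{thm:dos}, let $\mathcal J$ be a bounded open interval. Suppose that there are $\vartheta\in(0,1)$ and $c,C>0$ such that
\begin{equation}\label{eq:fm}
\E|G(x,y;E+i\eta)|^\vartheta\le Ce^{-c|x-y|}\qquad(x,y\in\Z^d,\ E\in\mathcal J,\ 0<\eta\le1).
\end{equation}
Then $\mathcal N$ has a $C^\infty$ density on $\mathcal J$.
\end{theorem}

For $\Delta+\lambda V$ with a Frostman law and $\lambda$ large, \eqref{eq:fm} holds at all energies \cite{AM93}. The density of states is then $C^\infty$ on the whole line, in every dimension. Dolai, Krishna, and Mallick \cite{DKM20} proved smoothness in the localized regime for site laws with smooth densities.

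The classical use of spectral averaging is the localization criterion of Simon and Wolff \cite{SW86}, which requires absolutely continuous site laws. Since Theorem~\ref{thm:local} involves only finitely many sites, it can play the same role for singular laws.

\begin{corollary}\label{cor:sw}
Under the hypotheses of Theorem~\ref{thm:wegner}, let $\mathcal J$ be an interval. Suppose that, for Lebesgue almost every $E\in\mathcal J$, almost surely
\begin{equation}\label{eq:sw}
\sup_{\eta>0}\|(H-E-i\eta)^{-1}\delta_x\|<\infty\qquad\text{for all }x\in\Z^d.
\end{equation}
Then almost surely $H$ has only pure point spectrum in $\mathcal J$.
\end{corollary}

\begin{remark}\label{rem:limits}
\begin{itemize}\item[]
\item[(i)] Some assumption on $\mu$ is necessary. For Bernoulli potentials on $\Z$ at large disorder, $\mathcal N$ is not absolutely continuous \cite{CKM87}.
\item[(ii)] The cube in Theorem~\ref{thm:local} must grow as $s\to0$. Take $\Lambda=B_L$ and an $s$-Frostman law supported on a set of box dimension $s$. Eigenvalues are Lipschitz functions of the potential, so they lie in a fixed null set if $s|B_L|<1$.
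\item[(iii)] The size $L$ does not depend on $b$. An $s$-Frostman law with unbounded support is a countable convex combination of $(s,b)$-regular laws with varying $b$. Hence $\mathcal N$ is absolutely continuous for such laws as well.
\item[(iv)] Our constants $L$ and $m$ are not explicit, so for $s>1/2$ the explicit bounds of \cite{LPPS26} are not superseded. We also do not prove that the density in Theorem~\ref{thm:dos} is smooth, or even continuous, outside the localized regime.
\end{itemize}
\end{remark}

\subsection{Main ideas of the proofs}

\noindent\textbf{Frequencies as field amplitudes.}
We split the law at each site $x$ into pieces of frequency $2^{j_x}$. We then write the reciprocal of a determinant as a Gaussian integral over fields $u=(u_x)$ with $u_x\in\C$. This is the bosonic part of the supersymmetric formalism used in \cite{CK86,KLS89}. Averaging over $v_x$ produces the factor $\widehat\mu(|u_x|^2)$, restricted to $|u_x|^2\approx2^{j_x}$. Each bond produces the kernel of a Fourier transform on $\R^2$.

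\noindent\textbf{A gain on each bond.}
The two multipliers and the Fourier transform attached to a bond $\{x,y\}$ form an operator of norm $O(2^{-\e(j_x+j_y)})$. This is an uncertainty principle, in the spirit of \cite{SVW98,BD17}. The multipliers are averages over opposite unipotent subgroups of $\SL_2(\R)$ in the oscillator representation. We estimate their product by the flattening and mixing strategy of Bourgain and Gamburd \cite{BG08}. The idea of applying that strategy to Frostman site laws is Bourgain's \cite{Bou12}.

\noindent\textbf{Volume against boundary.}
In the field variables, the bonds transverse to a fixed direction act by unimodular multipliers. The gains on parallel bonds therefore multiply throughout a cube, even though each layer has many sites. Everything outside the cube costs only a power of the frequencies near its boundary. Because $\Z^d$ has polynomial growth, there is a cube on which the gain exceeds this cost. Finally, the eigenvalue equation forces a high frequency at the center to continue along a path to the boundary. A large cube thus turns the small exponent $\e$ into decay of any prescribed order.

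\noindent\textbf{Organization.}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:bond} proves the estimate for one bond, and Section~\ref{sec:cube} derives the estimate on a cube. Section~\ref{sec:applications} proves the results stated above.

\section{Preliminaries}\label{sec:prelim}

The notation $X\lesssim Y$ allows a constant depending on $d,s,b$, on the size of the cube under consideration, and on auxiliary exponents such as $A,K,N$. Constants never depend on the frequency levels, on the particular regular laws, or on the admissible matrices defined below. Inner products are linear in the first variable. We write $\partial B_r=B_r\setminus B_{r-1}$ and $\widehat\nu(\tau)=\int e^{-i\tau v}\dd\nu(v)$.

\subsection{Dissipative matrices}

For an operator $M$, let $\Im M=(M-M^*)/2i$. We write $M_S$ and $M_{SO}$ for its blocks with respect to sets of sites $S$ and $O$.

\begin{lemma}\label{lem:schur}
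Let $M$ be a bounded operator on $\ell^2(\Lambda)$ with $-\Im M\ge D$, where $D$ is diagonal and $D\ge h>0$.
\begin{itemize}
\item[(i)] $M$ is invertible, $\|D^{1/2}M^{-1}D^{1/2}\|\le1$, and $\Im M^{-1}\ge hM^{-1}(M^{-1})^*$.
\item[(ii)] Let $\Lambda=S\sqcup O$ and $\widetilde M=M_S-M_{SO}M_O^{-1}M_{OS}$. Then $-\Im\widetilde M\ge h$, and
\begin{equation}\label{eq:block}
M^{-1}=\begin{pmatrix}0&0\\0&M_O^{-1}\end{pmatrix}
+\begin{pmatrix}1\\-M_O^{-1}M_{OS}\end{pmatrix}\widetilde M^{-1}
\begin{pmatrix}1&-M_{SO}M_O^{-1}\end{pmatrix}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
The operator $D^{-1/2}MD^{-1/2}$ has imaginary part at most $-1$, so it has an inverse of norm at most one. The identity $\Im M^{-1}=M^{-1}(-\Im M)(M^{-1})^*$ completes (i). For (ii), note that $\langle\widetilde M\xi,\xi\rangle=\langle Mw,w\rangle$ with $w=(\xi,-M_O^{-1}M_{OS}\xi)$. Formula \eqref{eq:block} is block inversion.
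\end{proof}

\begin{definition}
A matrix $W$ on $\ell^2(B_r)$ is \emph{admissible} if $W=T-Z-\Gamma$, where
\begin{itemize}
\item $T$ is a hopping matrix that is $b$-regular on $B_r$;
\item $Z$ is diagonal, with $|Z_x|\le b$ and $\Im Z_x>0$;
\item $\Im\Gamma\ge0$, and the entries of $\Gamma$ vanish outside $\partial B_r\times\partial B_r$.
\end{itemize}
\end{definition}

No bound on $\Gamma$ is assumed. In the setting of Theorem~\ref{thm:local}, put $B=B_L$ and $O=\Lambda\setminus B$. By the Schur complement formula, the compression of $(H-z)^{-1}$ to $\ell^2(B)$ is
\begin{equation}\label{eq:compress}
(V_B+W)^{-1},\qquad W=T_B-z-T_{BO}(H_O-z)^{-1}T_{OB}.
\end{equation}
This $W$ is admissible and does not depend on the potentials in $B$.

The next lemma contains the standard bounds obtained by averaging over one site.

\begin{lemma}\label{lem:one-site}
\begin{itemize}\item[]
\item[(i)] If $\mu$ is $(s,b)$-regular and $\Im\zeta\ge h>0$, then $\int\Im(v-\zeta)^{-1}\dd\mu(v)\lesssim h^{s-1}$.
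\item[(ii)] Let $S$ be finite, and let $W$ be a matrix on $\ell^2(S)$ with $-\Im W>0$. If the $v_x$, $x\in S$, are independent with $(s,b)$-regular laws, then $\Prob\{\|(V+W)^{-1}\|\ge Q\}\lesssim|S|Q^{-s}$ for all $Q>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y=\Im\zeta$. Decomposing dyadically in $|v-\Re\zeta|/y$ bounds the integral in (i) by a multiple of $\sum_{k\ge0}4^{-k}y^{-1}(2^ky)^s\lesssim h^{s-1}$.

For (ii), put $h=1/Q$ and $M=V+W-ih$. On the event in question, $\|M\xi\|\le2h$ for some unit vector $\xi$. Lemma~\ref{lem:schur}(i) then gives $\tr\Im M^{-1}\ge h\|M^{-1}\|^2\ge1/(4h)$. By Lemma~\ref{lem:schur}(ii), $M^{-1}(x,x)=(v_x-\zeta_x)^{-1}$, where $\zeta_x$ does not depend on $v_x$ and $\Im\zeta_x\ge h$. Thus $\E\tr\Im M^{-1}\lesssim|S|h^{s-1}$, and Markov's inequality applies.
\end{proof}

\subsection{Frequency decomposition of a site law}\label{sec:lp}

Fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Define $\phi$ by $\widehat\phi=\chi$. For an $(s,b)$-regular law $\mu$, set
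\[
\mu^{\le j}=\mu*\bigl(2^j\phi(2^j\cdot)\bigr)\quad(j\ge1),\qquad
\mu^1=\mu^{\le1},\qquad\mu^j=\mu^{\le j}-\mu^{\le j-1}\quad(j\ge2).
\]
These are Schwartz functions whose $L^1$ norms are uniformly bounded. We have $\widehat{\mu^j}=\chi_j\widehat\mu$, where $\chi_j$ is supported in $|\tau|\le2^{j+1}$. For $j\ge2$, the cutoff $\chi_j$ vanishes on $|\tau|\le2^{j-1}$, so $\int\mu^j=0$. If $F$ is bounded and Lipschitz, then
\begin{equation}\label{eq:lip}
\Bigl|\int F\dd\mu-\int F(v)\mu^{\le j}(v)\dd v\Bigr|\lesssim2^{-j}\operatorname{Lip}F.
\end{equation}

The function $\phi$ is entire and decays rapidly, uniformly in horizontal strips. Let $\nu$ be either $\mu^j$ or $\mu^{\le j}$, and let $F$ be bounded and holomorphic near the closed lower half-plane. Cauchy's theorem gives
\begin{equation}\label{eq:shift}
\int F(v)\nu(v)\dd v=\int F(v-i2^{-j})\nu(v-i2^{-j})\dd v,\qquad
\|\nu(\cdot-i2^{-j})\|_1\lesssim1.
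\end{equation}
Thus a site of frequency at most $2^j$ can be given the absorption $2^{-j}$ at a bounded cost.

\begin{definition}
A \emph{symbol of level $j$} is a function $\beta=\psi\,\widehat\omega$, where $\psi\in\{\chi_j,\chi_j'\}$ and $\omega$ is an $(s,3b)$-regular law.
\end{definition}

A symbol of level $j$ vanishes outside $\operatorname{supp}\chi_j$, and each of its derivatives is bounded uniformly in $j$.

\begin{lemma}\label{lem:symbols}
The Fourier transforms of $\mu^j(v)$ and $v\mu^j(v)$ are linear combinations of at most three symbols of level $j$, with coefficients $O(b)$.
\end{lemma}

\begin{proof}
The first transform is $\chi_j\widehat\mu$, and the second is $i\chi_j'\widehat\mu+\chi_j\widehat{v\mu}$. Write $v\mu=a\omega-2b\mu$, where $a=\int(v+2b)\dd\mu\in[b,3b]$. Then $\omega=(v+2b)\mu/a$ is a probability measure with $\omega\le3\mu$.
\end{proof}

\subsection{Flattening and the oscillator representation}

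Identify $\mathbf G=\PSL_2(\R)$ with its adjoint image, and give it the Hilbert--Schmidt distance. Let $P_\delta$ be the indicator function of the $\delta$-ball about the identity, normalized to have Haar integral one. For a subgroup $\mathbf H$, let $\mathbf H^{(\rho)}$ be its $\rho$-neighborhood.

The only deep result that we quote is the following case of a lemma of Boutonnet, Ioana, and Salehi Golsefidy. It rests on de Saxc\'e's product theorem \cite{dS15} and follows the flattening lemmas of \cite{BG08,BY13,BdS16}.

\begin{theorem}[{\cite[Lemma~4.1]{BISG17}}]\label{thm:flat}
Given $\alpha,\varsigma>0$, there are $\gamma_0,\gamma>0$ such that the following holds for all sufficiently small $\delta>0$. Let $\kappa$ be a symmetric Borel probability measure on $\mathbf G$, supported within distance $\delta^{-\gamma_0}$ of the identity. Suppose that $\|\kappa*P_\delta\|_2\ge\delta^{-\alpha}$ and that
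\[
(\kappa*\kappa)(\mathbf H^{(\rho)})\le\delta^{-\gamma}\rho^{\varsigma}
\]
for every $\rho\ge\delta$ and every proper closed connected subgroup $\mathbf H$. Then
\[
\|\kappa*\kappa*P_\delta\|_2\le\delta^\gamma\|\kappa*P_\delta\|_2.
\]
\end{theorem}

For $a\in\R$ and $r>0$, put
\[
\mathbf n(a)=\begin{pmatrix}1&0\\-2a&1\end{pmatrix},\qquad
\bar{\mathbf n}(a)=\begin{pmatrix}1&2a\\0&1\end{pmatrix},\qquad
\mathbf d(r)=\begin{pmatrix}r&0\\0&r^{-1}\end{pmatrix}.
\]
The oscillator representation is a continuous unitary representation $\varpi$ of $\SL_2(\R)$ on $L^2(\R^2)$; see \cite[Chapter~4]{Fol89} and \cite[Chapter~III]{HT92}. Writing $u\in\R^2$ for the variable and $\mathsf D=-i\nabla_u$, we have
\begin{equation}\label{eq:osc}
\varpi(\mathbf n(a))=e^{-ia|u|^2},\qquad
\varpi(\bar{\mathbf n}(a))=e^{-ia|\mathsf D|^2},\qquad
\varpi(\mathbf d(r))f(u)=r^{-1}f(u/r).
\end{equation}

\section{An uncertainty principle for one bond}\label{sec:bond}

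Identify $\R^2$ with $\C$. For $t\in\C\setminus\{0\}$, the operator
\[
\mathcal F_tf(u)=\frac{|t|}{\pi}\int_\C e^{-2i\Re(t\bar uu')}f(u')\dd u'
\]
is a rotated and rescaled Fourier transform, and is unitary on $L^2(\C)$.

\begin{proposition}\label{prop:bond}
There is $\e>0$, depending only on $s$, such that
\[
\bigl\|\beta_1(|u|^2)\,\mathcal F_t\,\beta_2(|u|^2)\bigr\|_{L^2\to L^2}\lesssim2^{-\e(j_1+j_2)}
\]
whenever $\beta_1,\beta_2$ are symbols of levels $j_1,j_2$ and $b^{-1}\le|t|\le b$.
\end{proposition}

We need one lemma on flattening and one on mixing.

\begin{lemma}\label{lem:flat}
There is an integer $n=n(s)$ with the following property. Let $\omega_1,\omega_2$ be $(s,3b)$-regular laws, and let $(2b)^{-2}\le c\le b^2$. Let $\kappa$ be the law in $\mathbf G$ of
\begin{equation}\label{eq:word}
\mathbf n(v)\,\bar{\mathbf n}(cw)\,\bar{\mathbf n}(-cw')\,\mathbf n(-v'),
\end{equation}
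where $v,v'\sim\omega_1$ and $w,w'\sim\omega_2$ are independent. Then $\|\kappa^{*n}*P_\delta\|_2\le\delta^{-1/8}$ for all $0<\delta\le\delta_0(s,b)$.
\end{lemma}

\begin{proof}
The measure $\kappa$ is symmetric. We first show that, for each fixed $k\ge1$,
\begin{equation}\label{eq:escape}
\kappa^{*k}(\mathbf H^{(\rho)})\lesssim_k\rho^{s/2}
\end{equation}
uniformly over proper closed connected subgroups $\mathbf H$. We may assume that $\rho\le1$.

Such a subgroup has dimension at most two, so it is solvable. By Lie's theorem, it fixes the complex line spanned by some unit vector $\xi\in\C^2$. The support of $\kappa^{*k}$ lies in a compact set depending only on $b$ and $k$. Hence any lift $g\in\SL_2(\R)$ of a point of this support that lies in $\mathbf H^{(\rho)}$ satisfies $|\det(g\xi,\xi)|\lesssim_k\rho$.

Write $g=\mathbf n(v)\bar{\mathbf n}(cw)g'$ and condition on $g'$, which is bounded and independent of $(v,w)$. We have
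\[
\mathbf n(v)\bar{\mathbf n}(cw)=\begin{pmatrix}1&2cw\\-2v&1-4cvw\end{pmatrix}.
\]
The coefficients of $1,v,w,vw$ in this matrix form a basis of $M_2(\C)$. The functional $m\mapsto\det(mg'\xi,\xi)$ has norm $\gtrsim_k1$. It follows that
\[
\det(g\xi,\xi)=(p_0+p_1w)+(p_2+p_3w)v,\qquad\max_i|p_i|\gtrsim_k1.
\]
For complex $a_0,a_1$, not both zero, and a regular law $\omega$, we have
\[
\omega\{v:|a_0+a_1v|\le r\}\lesssim\bigl(r/\max\{|a_0|,|a_1|\}\bigr)^s.
\]
Indeed, if $|a_1|\ge|a_0|/(6b)$, the set lies in an interval of length $2r/|a_1|$. Otherwise $|a_0+a_1v|\ge|a_0|/2$ on the support of $\omega$. Applied in $w$, this bound shows that
\[
\max\{|p_0+p_1w|,|p_2+p_3w|\}\ge\rho^{1/2}
\]
outside an event of probability $O_k(\rho^{s/2})$. Applying it next in $v$ proves \eqref{eq:escape}.

Take $\gamma$ from Theorem~\ref{thm:flat} with $\alpha=1/8$ and $\varsigma=s/2$. Put $i_0=\lceil2/\gamma\rceil$ and $n=2^{i_0}$. The norms $a_i=\|\kappa^{*2^i}*P_\delta\|_2$ are nonincreasing in $i$, and $a_0\lesssim\delta^{-3/2}$. Let $\delta$ be small in terms of $s$ and $b$. By \eqref{eq:escape} and Theorem~\ref{thm:flat}, each $i<i_0$ satisfies either $a_i\le\delta^{-1/8}$ or $a_{i+1}\le\delta^\gamma a_i$. Therefore $a_{i_0}\le\delta^{-1/8}$.
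\end{proof}

The next lemma is a form of the orthogonality relation for the affine group.

\begin{lemma}\label{lem:mix}
Let $\Omega\subset\SL_2(\R)$ be compact. If $\varphi\in L^2(\C)$ is supported in $\{|u|^2\ge R\}$, then
\[
\int_\Omega|\langle\varpi(g)\varphi,\varphi\rangle|^2\dd g\lesssim_\Omega R^{-1}\|\varphi\|_2^4.
\]
\end{lemma}

\begin{proof}
Use the Iwasawa coordinates $g=\mathbf n(a)\mathbf d(r)k$, with $k\in\mathrm{SO}(2)$. On $\Omega$, Haar measure is comparable to $da\,(dr/r)\,dk$. Fix $k$ and put $f=\varpi(k)\varphi$. For $w>0$, let
\[
f^\sharp(w)=\frac12\int_0^{2\pi}|f(\sqrt we^{i\theta})|^2\dd\theta,
\]
so that $\int_0^\infty f^\sharp=\|f\|_2^2$. Define $\varphi^\sharp$ in the same way. By \eqref{eq:osc} and the Cauchy--Schwarz inequality in $\theta$,
\[
\langle\varpi(\mathbf n(a)\mathbf d(r))f,\varphi\rangle=\int_0^\infty e^{-iaw}F_r(w)\dd w,\qquad
|F_r(w)|^2\le r^{-2}f^\sharp(w/r^2)\,\varphi^\sharp(w).
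\]
Moreover, $\int_0^\infty r^{-2}f^\sharp(w/r^2)\,dr/r=\|f\|_2^2/(2w)$. Plancherel's theorem in $a$ now gives
\[
\iint|\langle\varpi(\mathbf n(a)\mathbf d(r))f,\varphi\rangle|^2\dd a\,\frac{dr}r
\le\pi\|f\|_2^2\int_R^\infty\frac{\varphi^\sharp(w)}w\dd w\le\frac\pi R\|\varphi\|_2^4.
\]
Integration in $k$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bond}]
Transposition exchanges the two symbols and replaces $t$ by $\bar t$. We may therefore assume that $j:=j_1\ge j_2$. We may also assume that $j$ is large in terms of $s$ and $b$.

Write $\beta_i=\psi_i\widehat\omega_i$ and $c=1/(4|t|^2)$. Since $\mathcal F_t|u|^2\mathcal F_t^{-1}=c|\mathsf D|^2$, it suffices to estimate
\[
U=\beta_1(|u|^2)\,\beta_2(c|\mathsf D|^2)=\psi_1(|u|^2)\,XY\,\psi_2(c|\mathsf D|^2),
\]
where, by \eqref{eq:osc},
\[
X=\int\varpi(\mathbf n(v))\dd\omega_1(v),\qquad Y=\int\varpi(\bar{\mathbf n}(cw))\dd\omega_2(w).
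\]
Let $\|f\|_2=1$ and set $\varphi=\psi_1(|u|^2)Uf$. Then $\|\varphi\|_2\lesssim1$ and
\[
\|Uf\|_2^4\le\|U^*Uf\|_2^2\lesssim\|Y^*X^*\varphi\|_2^2=\langle\mathcal S\varphi,\varphi\rangle,\qquad\mathcal S=XYY^*X^*\ge0.
\]
With $n$ as in Lemma~\ref{lem:flat}, the spectral theorem and Jensen's inequality give $\langle\mathcal S\varphi,\varphi\rangle^n\lesssim\langle\mathcal S^n\varphi,\varphi\rangle$. The operator $\mathcal S$ is the average of $\varpi$ over the words \eqref{eq:word}. Hence
\begin{equation}\label{eq:jensen}
\|Uf\|_2^{4n}\lesssim\int_{\mathbf G}\Phi\dd\kappa^{*n},\qquad
\Phi(\pm g)=|\langle\varpi(g)\varphi,\varphi\rangle|+|\langle\varpi(-g)\varphi,\varphi\rangle|.
\end{equation}

We next smooth the measure in \eqref{eq:jensen}. The function $\varphi$ is supported in $2^{j-1}\le|u|^2\le2^{j+1}$. It is the product of two factors. The first is $(\psi_1\beta_1)(|u|^2)$, whose derivatives of order $k$ are $O(2^{kj/2})$. The second is bounded in $L^2$ and has Fourier support in $|\xi|\lesssim2^{j/2}$. Therefore
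\[
\bigl\||u|^2\varphi\bigr\|_2+\bigl\||\mathsf D|^2\varphi\bigr\|_2+\|(u\cdot\nabla+1)\varphi\|_2\lesssim2^j.
\]
Let $\delta=2^{-2j}$. A point of the $\delta$-ball in $\mathbf G$ has a lift $g'=\mathbf n(a)\mathbf d(r)\bar{\mathbf n}(a')$ with $|a|+|r-1|+|a'|\lesssim\delta$. By \eqref{eq:osc} and the triangle inequality, $\|\varpi(g')\varphi-\varphi\|_2\lesssim2^{-j}$. Consequently $|\Phi(gg')-\Phi(g)|\lesssim2^{-j}$ for every $g$.

The function $\kappa^{*n}*P_\delta$ is supported in a compact set $\Omega$ depending only on $s$ and $b$. Lemmas~\ref{lem:flat} and~\ref{lem:mix} yield
\[
\int\Phi\dd\kappa^{*n}\lesssim2^{-j}+\|\kappa^{*n}*P_\delta\|_2\|\Phi\|_{L^2(\Omega)}
\lesssim2^{-j}+2^{j/4}2^{-j/2}\lesssim2^{-j/4}.
\]
Thus $\|U\|\lesssim2^{-j/(16n)}$. Since $j_1+j_2\le2j$, we may take $\e=1/(32n)$.
\end{proof}

\section{Frequency estimates on a cube}\label{sec:cube}

This section proves the central estimate. It says that a piece of high frequency at the center of a large cube contributes very little to the averaged Green's function, whatever the boundary condition.

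\begin{proposition}\label{prop:cube}
Given $A,K\ge1$, there is $L=L(d,s,A,K)$ such that the following holds. Let $W$ be admissible on $B_L$, and let $\mu_x$, $x\in B_L$, be $(s,b)$-regular laws. Let $(j_x)_{x\in B_L}$ be positive integers with $j_0\ge2$ and $j_x\le Kj_0$ for every $x$. Then, for all $p,q\in B_L$,
\begin{equation}\label{eq:cube}
\Bigl|\int_{\R^{B_L}}(V+W)^{-1}(p,q)\prod_{x\in B_L}\mu_x^{j_x}(v_x)\dd v\Bigr|\lesssim2^{-Aj_0}.
\end{equation}
\end{proposition}

\subsection{Two bounds for a Gaussian integral}

Given the levels $(j_x)$, set
\[
J(r)=\sum_{x\in B_r}j_x.
\]
Let $\ell\ge2$, let $W=T-Z-\Gamma$ be admissible on $B_\ell$, and let $\beta_x$ be a symbol of level $j_x$ for each $x\in B_\ell$. Define
\begin{equation}\label{eq:I}
\mathcal I=\int_{\C^{B_\ell}}e^{-i\langle Wu,u\rangle}\prod_{x\in B_\ell}\beta_x(|u_x|^2)\dd u.
\end{equation}
The exponential factors as
\begin{equation}\label{eq:factor}
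e^{-i\langle Wu,u\rangle}=e^{i\langle\Gamma u,u\rangle}\prod_xe^{iZ_x|u_x|^2}\prod_{\text{bonds }\{x,y\}}e^{-2i\Re(T(x,y)\bar u_xu_y)}.
\end{equation}
Every factor has modulus at most one, and the first involves only the variables on $\partial B_\ell$. Each $u_x$ ranges over a set of area $O(2^{j_x})$, so $|\mathcal I|\lesssim2^{J(\ell)}$. We improve this bound in two ways.

\begin{lemma}\label{lem:volume}
With $\e$ as in Proposition~\ref{prop:bond},
\[
|\mathcal I|\lesssim2^{J(\ell)-(1+\e)J(\ell-2)}.
\]
\end{lemma}

\begin{proof}
Fix the variables on $\partial B_\ell$. They range over a set of volume $O(2^{J(\ell)-J(\ell-1)})$. Divide $B_{\ell-1}$ into the layers $\{r\}\times Q$, where $|r|\le\ell-1$ and $Q=\{-\ell+1,\dots,\ell-1\}^{d-1}$. When $d=1$, the set $Q$ is a single point. We regard the variables of each layer as a point of $\C^Q$.

On $L^2(\C^Q)$, let $\mathcal B_r$ be multiplication by the product of the symbols in layer $r$. Let $m_r$ be multiplication by the product of those factors in \eqref{eq:factor} that come from the sites of layer $r$, the bonds within that layer, and the bonds joining it to $\partial B_\ell$. Then $\|m_r\|\le1$, and $m_r$ commutes with $\mathcal B_r$.

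The bonds from layer $r$ to layer $r+1$ give, up to a bounded constant, the kernel of the unitary operator
\[
\mathcal U_r=\bigotimes_{y\in Q}\mathcal F_{T((r,y),(r+1,y))}.
\]
The remaining factors in \eqref{eq:factor} depend only on the fixed variables. Let $f_\pm$ be the indicator function of the support of $\mathcal B_{\pm(\ell-1)}$. The integral over the variables in $B_{\ell-1}$ is then a bounded multiple of
\begin{equation}\label{eq:transfer}
\bigl\langle(m\mathcal B)_{-\ell+1}\,\mathcal U_{-\ell+1}\,(m\mathcal B)_{-\ell+2}\cdots\mathcal U_{\ell-2}\,(m\mathcal B)_{\ell-1}f_+,\ f_-\bigr\rangle,
\end{equation}
where $(m\mathcal B)_r=m_r\mathcal B_r$. The two extreme layers are disjoint subsets of $\partial B_{\ell-1}$, so
\[
\|f_+\|_2\|f_-\|_2\lesssim2^{J(\ell-1)-J(\ell-2)}.
\]

Group the layers into consecutive pairs $(r,r+1)$, starting from the first and leaving the last one unpaired. A pair contributes the operator $m_r(\mathcal B_r\mathcal U_r\mathcal B_{r+1})m_{r+1}$. The middle factor is a tensor product over $y\in Q$ of the operators in Proposition~\ref{prop:bond}. Hence
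\[
\|\mathcal B_r\mathcal U_r\mathcal B_{r+1}\|\lesssim\prod_{y\in Q}2^{-\e(j_{(r,y)}+j_{(r+1,y)})}.
\]
Different pairs are joined by unitary operators, and the paired layers cover $B_{\ell-2}$. Thus \eqref{eq:transfer} is $O(2^{J(\ell-1)-(1+\e)J(\ell-2)})$. Integrating over the boundary variables proves the lemma.
\end{proof}

For a coordinate vector $e\in\{\pm e_1,\dots,\pm e_d\}$, let $\mathcal C_e(x)$ consist of $x+e$ and all its neighbors other than $x$. A step from $x$ to a point of $\mathcal C_e(x)$ advances by one or two in the direction $e$, and changes each other coordinate by at most one.

A solution of the eigenvalue equation that is large at $x$ must be large somewhere in $\mathcal C_e(x)$. This cone property is a standard tool in discrete unique continuation; see \cite{LZ22}. The next lemma is its analogue for frequencies.

\begin{lemma}\label{lem:cone}
Let $x\in B_{\ell-2}$ and $g>0$, and suppose that $j_y\le j_x-g$ for every $y\in\mathcal C_{e_1}(x)$. Then, for every integer $N\ge1$,
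\[
|\mathcal I|\lesssim_N2^{J(\ell)-Ng}.
\]
\end{lemma}

\begin{proof}
By the trivial bound, we may assume that $g$ is large in terms of $b$ and $d$. In particular, $j_x\ge2$. The site $x'=x+e_1$ does not lie on $\partial B_\ell$. Hence the integral in $u_{x'}$ alone is
\begin{equation}\label{eq:onevar}
\int_\C\beta_{x'}(|u|^2)e^{iZ_{x'}|u|^2}e^{-2i\Re(\bar u\xi)}\dd u,\qquad\xi=\sum_yT(x',y)u_y.
\end{equation}
On the support of the other symbols,
\[
|\xi|\ge b^{-1}2^{(j_x-1)/2}-2db\,2^{(j_x-g+1)/2}\gtrsim2^{j_x/2}.
\]
The amplitude $\beta_{x'}(|u|^2)e^{iZ_{x'}|u|^2}$ is supported in a disc of area $O(2^{j_{x'}})$. Its derivatives of order $k$ are $O_k(2^{kj_{x'}/2})$, because $|Z_{x'}|\le b$ and $\Im Z_{x'}>0$. Integrating by parts $2N$ times bounds \eqref{eq:onevar} by
\[
C_N2^{j_{x'}}2^{N(j_{x'}-j_x)}\le C_N2^{j_{x'}-Ng}.
\]
We estimate the remaining integrations trivially.
\end{proof}

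\subsection{Proof of Proposition~\ref{prop:cube}}

Choose $L\ge8$ so large that
\begin{equation}\label{eq:L}
(1+\e/2)^{L/6-1}>K(2L+1)^d,\qquad\e L/32\ge A+2K.
\end{equation}
Since $\e$ depends only on $s$, this choice depends only on $d,s,A,K$.

\noindent\textbf{Step 1: A cube with a light boundary.}
There is an integer $\ell$ with $L/2\le\ell\le L-1$ such that
\begin{equation}\label{eq:folner}
J(\ell+1)\le(1+\e/2)J(\ell-2).
\end{equation}
Otherwise, increasing $\ell$ in steps of three would give $J(L)\ge(1+\e/2)^{L/6-1}j_0$. Since $J(L)\le K(2L+1)^dj_0$, this contradicts \eqref{eq:L}. Put $S=B_\ell$ and $O=B_L\setminus S$.

\noindent\textbf{Step 2: Eliminating the exterior.}
The entries of $(V+W)^{-1}$ are bounded and holomorphic in each $v_x$ near the closed lower half-plane. Apply \eqref{eq:shift} at every site of $O$. It then suffices to bound the integral over $v_S=(v_x)_{x\in S}$, uniformly over fixed complex values $v_x$, $x\in O$, with $\Im v_x=-2^{-j_x}$.

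For such values, $M=V+W$ satisfies $-\Im M_O\ge D$, where $D=\operatorname{diag}(2^{-j_x})_{x\in O}$. By Lemma~\ref{lem:schur}(i),
\begin{equation}\label{eq:exterior}
\|D^{1/2}M_O^{-1}D^{1/2}\|\le1,\qquad\|M_O^{-1}\|\le2^{Kj_0}.
\end{equation}
Since $S$ does not meet $\partial B_L$, we have $M_{SO}=T_{SO}=M_{OS}^*$. The Schur complement of $M_O$ is therefore $V_S+W'$, where
\[
W'=T_S-Z_S-\Gamma',\qquad\Gamma'=T_{SO}M_O^{-1}T_{OS}.
\]
The matrix $W'$ is admissible on $B_\ell$ and does not depend on $v_S$.

Insert \eqref{eq:block} into the integral. The first term does not depend on $v_S$, so it integrates to zero because $\int\mu_0^{j_0}=0$. The two outer factors in the second term are also independent of $v_S$, and have norm $O(2^{Kj_0})$. It therefore remains to prove that, for $p',q'\in S$,
\begin{equation}\label{eq:reduced}
\Bigl|\int_{\R^S}(V_S+W')^{-1}(p',q')\prod_{x\in S}\mu_x^{j_x}(v_x)\dd v_S\Bigr|\lesssim2^{-(A+2K)j_0}.
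\end{equation}

\noindent\textbf{Step 3: Minors and the Gaussian integral.}
The matrix $\Gamma'$ involves only the entries of $M_O^{-1}$ indexed by $\partial B_{\ell+1}$. Minors of a contraction have modulus at most one. By \eqref{eq:exterior}, every minor of $M_O^{-1}$ with rows and columns in $\partial B_{\ell+1}$ is thus bounded by
\[
\prod_{x\in\partial B_{\ell+1}}2^{j_x}=2^{J(\ell+1)-J(\ell)}.
\]
By the Cauchy--Binet formula, the minors of $\Gamma'$ obey the same bound up to a constant. So do the minors of $W'$. Indeed, a minor of a sum is a signed sum of products of minors of the two summands, and $T_S-Z_S$ has bounded entries.

Cramer's rule now gives
\[
(V_S+W')^{-1}(p',q')=\sum_{X\subset S}\frac{c_X\prod_{x\in X}v_x}{\det(V_S+W')},\qquad|c_X|\lesssim2^{J(\ell+1)-J(\ell)},
\]
where each $c_X$ is either zero or, up to sign, a minor of $W'$. Since $-\Im W'>0$,
\[
\frac1{\det(V_S+W')}=\Bigl(\frac i\pi\Bigr)^{|S|}\int_{\C^S}e^{-i\langle W'u,u\rangle}\prod_{x\in S}e^{-iv_x|u_x|^2}\dd u.
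\]
This integral converges absolutely, uniformly in $v_S\in\R^S$, so we may integrate in $v_S$ first. Each site then contributes the Fourier transform of $\mu_x^{j_x}$ or of $v\mu_x^{j_x}$, evaluated at $|u_x|^2$. By Lemma~\ref{lem:symbols}, the left side of \eqref{eq:reduced} is at most a constant times
\begin{equation}\label{eq:total}
2^{J(\ell+1)-J(\ell)}\max|\mathcal I|.
\end{equation}
Here the maximum is over a bounded number of integrals \eqref{eq:I}, with matrix $W'$ and levels $(j_x)$.

\noindent\textbf{Step 4: The two cases.}
Suppose first that some $x\in B_{\ell-2}$ satisfies the hypothesis of Lemma~\ref{lem:cone} with $g=j_0/L$. Then \eqref{eq:total} is $O_N(2^{J(\ell+1)-Nj_0/L})$. Since $J(\ell+1)\le K(2L+1)^dj_0$, a sufficiently large $N$ gives \eqref{eq:reduced}.

Otherwise, every $x\in B_{\ell-2}$ has a point $y\in\mathcal C_{e_1}(x)$ with $j_y>j_x-j_0/L$. Starting at $x_0=0$, we obtain sites $x_k\in B_{2k}$, for $0\le2k\le\ell-2$, with
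\[
j_{x_k}\ge j_0(1-k/L)\ge j_0/2.
\]
They are distinct because their first coordinates increase, and there are $\lfloor\ell/2\rfloor\ge L/8$ of them. Hence $J(\ell-2)\ge Lj_0/16$. By Lemma~\ref{lem:volume} and \eqref{eq:folner}, the quantity \eqref{eq:total} is at most a constant times
\[
2^{J(\ell+1)-(1+\e)J(\ell-2)}\le2^{-\e J(\ell-2)/2}\le2^{-\e Lj_0/32}.
\]
The second condition in \eqref{eq:L} gives \eqref{eq:reduced}, and the proposition follows.\qed

\section{Spectral applications}\label{sec:applications}

\subsection{Local averaging and the density of states}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $K=\lceil3+4/s\rceil$, and take $L$ from Proposition~\ref{prop:cube} with this $K$ and $A=1$. Put $B=B_L$, $B'=B\setminus\{0\}$, and $v'=(v_x)_{x\in B'}$. Let $\mu_x$ be the law of $v_x$. With $W$ as in \eqref{eq:compress} and $M=V_B+W$, we have
\[
G(0,0;z)=\frac1{v_0-\Sigma(v')},\qquad\Sigma(v')=z+T_{0B'}M_{B'}^{-1}T_{B'0},\qquad\Im\Sigma\ge\Im z.
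\]

\noindent\textbf{Step 1: Decomposing the central law.}
For $\Im\zeta>0$, let
\[
h_j(\zeta)=\int\frac{\mu_0^j(v)}{v-\zeta}\dd v=i\int_0^\infty\chi_j(\tau)\widehat{\mu_0}(\tau)e^{i\tau\zeta}\dd\tau.
\]
Then $|h_j|\lesssim2^j$ and $|h_j'|\lesssim4^j$ throughout the upper half-plane. By \eqref{eq:lip}, the series $\sum_jh_j(\zeta)$ converges to $\int(v-\zeta)^{-1}\dd\mu_0(v)$, uniformly on $\Im\zeta\ge\Im z$. Therefore
\begin{equation}\label{eq:series}
\E\,G(0,0;z)=\sum_{j\ge1}\E\,h_j(\Sigma).
\end{equation}
The first term is $O(1)$. Fix $j\ge2$.

\noindent\textbf{Step 2: Truncating the other laws.}
Let $n=Kj$ and $Q=2^{2j/s}$. Replacing $\mu_x$ by $\mu_x^{\le n}$ at every site of $B'$ changes $\E\,h_j(\Sigma)$ by
\begin{equation}\label{eq:trunc}
\int_{\R^{B'}}\E\bigl[h_j(\Sigma(v'+2^{-n}w))-h_j(\Sigma(v'))\bigr]\prod_{x\in B'}\phi(w_x)\dd w.
\end{equation}
Suppose that $\|M_{B'}^{-1}\|\le Q$ at $v'$. If $2^{-n}|w|_\infty Q\le1/2$, the resolvent identity gives
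\[
|\Sigma(v'+2^{-n}w)-\Sigma(v')|\lesssim2^{-n}|w|_\infty Q^2.
\]
The bracket in \eqref{eq:trunc} is then $O(4^j2^{-n}|w|_\infty Q^2)$. If $2^{-n}|w|_\infty Q>1/2$, the same bound follows from $|h_j|\lesssim2^j$.

By Lemma~\ref{lem:one-site}(ii), the event $\|M_{B'}^{-1}\|>Q$ has probability $O(Q^{-s})$, and on it the bracket is $O(2^j)$. Hence \eqref{eq:trunc} is at most a constant times
\[
4^j2^{-n}Q^2+2^jQ^{-s}\lesssim2^{-j}.
\]

\noindent\textbf{Step 3: Summation.}
Expand $\mu_x^{\le n}=\sum_{j_x\le Kj}\mu_x^{j_x}$ at each site of $B'$. The truncated expectation becomes a sum of $(Kj)^{|B'|}$ integrals of the form \eqref{eq:cube}, with $j_0=j$ and $p=q=0$. Each is $O(2^{-j})$. Thus
\[
|\E\,h_j(\Sigma)|\lesssim j^{|B'|}2^{-j},
\]
uniformly in $z$ and in the exterior. Summing in \eqref{eq:series} proves \eqref{eq:local}.

The function $\E\,G(0,0;z)$ is the Stieltjes transform of $\E\,\sigma_0$, so Stieltjes inversion gives the density bound on $(-b,b)$. The hypotheses persist when $b$ is increased. Hence $\E\,\sigma_0$ is absolutely continuous on all of $\R$.
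\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dos}]
Choose $b$ so that $\mu$ is $(s,b)$-regular and $\|H\|<b$ almost surely. Condition on the potentials outside $B_L$ and apply Theorem~\ref{thm:local}. The resulting bound does not depend on those potentials, so it holds for $\mathcal N$.
\end{proof}

\subsection{Jacobi operators}

\begin{proof}[Proof of Corollary~\ref{cor:jacobi}]
Let $L=L(1,s)$, $m=2L+2$, and $p=L+1$. The intervals of radius $L$ about $p$ and $p+1$ lie in $\{1,\dots,m\}$. By Theorem~\ref{thm:local} with $b$ sufficiently large, $\E\,\sigma_p$ and $\E\,\sigma_{p+1}$ have bounded densities.

The three-term recurrence expresses any finitely supported $u$ as
\[
u=P_1(H)\delta_p+P_2(H)\delta_{p+1},
\]
where the degrees and coefficients of the polynomials $P_1,P_2$ are bounded uniformly in the realization. Hence $\sigma_u\le C_u(\sigma_p+\sigma_{p+1})$, and $\E\,\sigma_u$ has a bounded density.

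If $X\subset\R$ is a null set, it follows that almost surely $\one_X(H)\delta_x=0$ for all $x$. Thus $\one_X(H)=0$ almost surely, which gives absolute continuity for every $u\in\ell^2$. In the finite case, the law of each ordered eigenvalue is bounded by $\sum_{x=1}^n\E\,\sigma_x$.
\end{proof}

\subsection{Eigenvalue counting in boxes}

\begin{proof}[Proof of Theorem~\ref{thm:wegner}]
Let $L=L(d,s)$ and $n_0=2^dL+2$, and put $\Lambda^\circ=\{x:x+B_L\subset\Lambda\}$. Since $\|H_\Lambda\|\le(2d+1)b$, Theorem~\ref{thm:local} with a larger value of $b$ gives
\begin{equation}\label{eq:interior}
\E\langle\one_I(H_\Lambda)\delta_x,\delta_x\rangle\lesssim|I|\qquad(x\in\Lambda^\circ).
\end{equation}

To include the sites near the boundary, let $\psi$ be an eigenfunction of $H_\Lambda$. If $x$ and $x+e$ belong to $\Lambda$, the eigenvalue equation at $x+e$ shows that $|\psi(x)|\lesssim|\psi(y)|$ for some $y\in\mathcal C_e(x)\cap\Lambda$.

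Start from any $x\in\Lambda$, and put $r_i=2^{d-i}L$. For $i=1,\dots,d$ in turn, take such steps in the direction $e_i$ or $-e_i$ until the $i$th coordinate is at distance at least $r_i$ from both corresponding faces. Stage $i$ requires at most $r_i$ steps. The later stages change the $i$th coordinate by at most $\sum_{k>i}r_k=r_i-L$. We therefore reach a site $x'\in\Lambda^\circ$ with
\[
|x'-x|_\infty\le2^{d+1}L,\qquad|\psi(x)|\lesssim|\psi(x')|.
\]
It follows that $\|\psi\|^2\lesssim\sum_{x\in\Lambda^\circ}|\psi(x)|^2$. Summing over an orthonormal family of eigenfunctions with eigenvalues in $I$, and using \eqref{eq:interior}, proves \eqref{eq:wegner}.

For \eqref{eq:minami} we use the rank-one argument of \cite{CGK09}, as in \cite{Bou14}. Write $N=N_\Lambda(I)$, and let $N^{(x)}$ be the same count after $v_x$ has been replaced by an independent copy. Interlacing gives $N-1\le N^{(x)}$. Hence
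\[
N(N-1)\le\sum_{x\in\Lambda}\langle\one_I(H_\Lambda)\delta_x,\delta_x\rangle\,N^{(x)}.
\]
If $E$ is the center of $I$, the first factor in each term is at most
\[
2|I|\Im\,(H_\Lambda-E-i|I|)^{-1}(x,x).
\]
By Lemmas~\ref{lem:schur}(ii) and~\ref{lem:one-site}(i), its average over $v_x$ is $O(|I|^s)$. The second factor is independent of $v_x$, and its expectation is bounded by \eqref{eq:wegner}. This proves \eqref{eq:minami}.
\end{proof}

\subsection{Smoothness in the localized regime}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $F(z)=\E\,G(0,0;z)$. We show that, for each $k\ge1$,
\begin{equation}\label{eq:derivative}
|F^{(k)}(E+i\eta)|\lesssim\eta^{-1/2}\qquad(E\in\mathcal J,\ 0<\eta\le1/2).
\end{equation}
In this proof, constants may also depend on $k$, $\mathcal J$, and the constants in \eqref{eq:fm}. Integrating \eqref{eq:derivative} in $\eta$ shows that $F$ and all its derivatives converge uniformly on $\mathcal J$ as $\eta\downarrow0$. This gives the theorem.

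Fix $k$, put $z=E+i\eta$, and set
\[
\theta=\frac1{2(dk+k+1)},\qquad R=\eta^{-\theta},\qquad n=\lceil\theta\log_2(1/\eta)\rceil.
\]

\noindent\textbf{Step 1: Removing distant sites.}
We have
\[
F^{(k)}(z)=k!\sum_{y_1,\dots,y_k\in\Z^d}\E\bigl[G(0,y_1)G(y_1,y_2)\cdots G(y_k,0)\bigr].
\]
If $\max_i|y_i|_\infty=r$, one of the factors joins two sites at distance at least $r/k$. By \eqref{eq:fm} and $\|G\|\le\eta^{-1}$, the corresponding term is $O(\eta^{-k-1}e^{-cr/k})$. The terms with $r>R$ therefore have sum $O(1)$. Symmetrizing the others gives
\begin{equation}\label{eq:symmetrized}
F^{(k)}(z)=(-1)^k\sum_{y_1,\dots,y_k\in B_R}\E\bigl[\partial_{v_{y_1}}\cdots\partial_{v_{y_k}}G(0,0)\bigr]+O(1).
\end{equation}

\noindent\textbf{Step 2: Low frequencies.}
Fix a term of \eqref{eq:symmetrized}, and let $Y=\{0,y_1,\dots,y_k\}$. We replace $\mu$ by $\mu^{\le n}$ at the sites of $Y$, one site at a time. Once all the replacements are made, \eqref{eq:shift} adds the absorption $2^{-n}$ at each site of $Y$. Lemma~\ref{lem:schur}(i) then gives $|G(p,q)|\le2^n$ for $p,q\in Y$. The derivative is a sum of $k!$ products of $k+1$ such entries, up to sign. Its integral is therefore $O(2^{n(k+1)})=O(\eta^{-\theta(k+1)})$.

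\noindent\textbf{Step 3: The error in one replacement.}
Consider the replacement at $y\in Y$. The error is the integral of the derivative against a signed product measure. This measure has the factor $\mu-\mu^{\le n}$ at $y$, the factor $\mu^{\le n}$ at some other sites of $Y$, and the factor $\mu$ elsewhere. Its total variation is $O(1)$.

Let $G_\zeta$ be the Green's function obtained by adding complex numbers $\zeta_x$, with $|\zeta_x|\le\eta/2$, to the potentials on $Y$. Then $\|G_\zeta\|\le2/\eta$. We claim that the integral of $G_\zeta(0,0)$ against the signed product measure is $O(\eta^k)$, uniformly in $\zeta$. By Cauchy's estimates in $\zeta$, this implies that the error is $O(1)$.

To prove the claim, take $L$ from Proposition~\ref{prop:cube} with $A=(k+3)/\theta$ and $K=(k+2)/\theta+1$. Let $B=y+B_L$, and fix the potentials outside $B$. Put $n'=\lceil(k+2)\log_2(1/\eta)\rceil$, so that $n\le n'\le Kn$. The function $G_\zeta(0,0)$ is Lipschitz in each potential with constant $4\eta^{-2}$. By \eqref{eq:lip}, replacing every occurrence of $\mu$ in $B$ by $\mu^{\le n'}$ costs $O(2^{-n'}\eta^{-2})=O(\eta^k)$.

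What remains is a sum of at most $(n')^{|B|}$ integrals against products $\prod_{x\in B}\mu^{j_x}$, with $j_y>n$ and $j_x\le n'\le Kj_y$ for all $x\in B$. By \eqref{eq:block},
\[
G_\zeta(0,0)=a+\sum_{p,q\in B}a_p\,G_\zeta(p,q)\,a_q',\qquad|a_p|+|a_q'|\lesssim\eta^{-1},
\]
where $a,a_p,a_q'$ do not depend on the potentials in $B$. The term $a$ integrates to zero, since $j_y\ge2$. The compression of $G_\zeta$ to $B$ has the form $(V_B+W)^{-1}$, where $W$ is admissible on the translated cube for a sufficiently large $b$. Proposition~\ref{prop:cube} bounds each integral by $O(\eta^{-2}2^{-An})=O(\eta^{k+1})$. The number of integrals is at most a power of $\log(1/\eta)$, so the claim follows.

Steps 2 and 3 show that each term of \eqref{eq:symmetrized} is $O(\eta^{-\theta(k+1)})$. There are $O(\eta^{-\theta dk})$ terms, and the choice of $\theta$ gives \eqref{eq:derivative}.
\end{proof}

\subsection{The Simon--Wolff criterion}

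\begin{proof}[Proof of Corollary~\ref{cor:sw}]
Fix $x\in\Z^d$ and let $B=x+B_L$, with $L=L(d,s)$. By Fubini's theorem, almost every configuration outside $B$ can be completed to an operator $H^0$ that satisfies \eqref{eq:sw} on a Borel set $\mathcal E\subset\mathcal J$ of full Lebesgue measure. Fix this exterior configuration, together with $H^0$ and $\mathcal E$. By Theorem~\ref{thm:local}, $\sigma_x(\mathcal J\setminus\mathcal E)=0$ for almost every choice of the potentials in $B$. It remains to show that $\sigma_x$ is purely atomic on $\mathcal E$.

Let $\iota:\ell^2(B)\to\ell^2(\Z^d)$ be the inclusion, and write $H=H^0+\iota U\iota^*$. Fix $E\in\mathcal E$. By \eqref{eq:sw} and the spectral theorem, $\Psi_\eta=(H^0-E-i\eta)^{-1}\iota$ converges in norm, as $\eta\downarrow0$, to an operator $\Psi_0$ with $(H^0-E)\Psi_0=\iota$. In particular, $\Psi_0$ is injective. For $\eta\ge0$,
\[
(H-E-i\eta)\Psi_\eta=\iota\,(1+U\iota^*\Psi_\eta).
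\]
If the finite matrix $1+U\iota^*\Psi_0$ annihilates some $w\ne0$, then $\Psi_0w$ is an eigenvector of $H$ with eigenvalue $E$. This happens for only countably many $E$.

For every other $E\in\mathcal E$, the operator
\[
(H-E-i\eta)^{-1}\iota=\Psi_\eta(1+U\iota^*\Psi_\eta)^{-1}
\]
stays bounded as $\eta\downarrow0$. Hence $\int|\lambda-E|^{-2}\dd\sigma_x(\lambda)<\infty$, and so $\sigma_x((E-r,E+r))=o(r)$ as $r\to0$. The set of points with this property is $\sigma_x$-null. Thus the restriction of $\sigma_x$ to $\mathcal J$ is almost surely carried by a countable set. Since $x$ was arbitrary, the corollary follows.
\end{proof}

\end{document}
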